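\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Fat Cantor sets and finite free entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a tuple of $n\geq2$ selfadjoint elements with finite microstates free entropy. We show that one entry of $X$ can be changed by an operator of arbitrarily small rank, with an arbitrarily small loss of free entropy, so that the new tuple generates a $\mathrm{II}_1$ factor $M$ which is not a free product. Moreover, every continuous deformation of $M$, in $M$ or in $M*L(\mathbb F_\infty)$, is inner, and $M$ can be made to contain any given separable Connes embeddable algebra. Thus free entropy arbitrarily close to that of a semicircular family does not force a free product decomposition. The construction is a free analogue of a totally disconnected set of nearly full measure.
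\end{abstract}
\maketitle

\section*{introduction}

Lebesgue measure does not detect connectedness. Every subset of $\mathbb R^n$ of finite positive measure contains a totally disconnected compact set, a fat Cantor set, of almost the same measure. This paper proves a counterpart for Voiculescu's free entropy and draws the consequences for von Neumann algebras.

Let $X=\{x_1,\ldots,x_n\}$ be a selfadjoint tuple in a von Neumann algebra with a faithful normal tracial state $\varphi$. Write $\Gamma_R(X;p,k,\gamma)$ for the set of $n$-tuples of selfadjoint $k\times k$ matrices of norm at most $R$ whose normalized moments of order at most $p$ are within $\gamma$ of those of $X$. With volume computed from the normalized Hilbert--Schmidt norm, the free entropy \cite{v2} is
\[
\chi(X)=\inf_{p,\gamma}\ \limsup_{k\to\infty}\left[k^{-2}\log\vol\Gamma_R(X;p,k,\gamma)+n\log k\right].
\]
Every $R>\max\|x_i\|$ gives the same value.

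If $n\geq2$ and $\chi(X)>-\infty$, then $W^*(X)$ resembles a free product in many ways. It has no Cartan subalgebra and fails property $\Gamma$ \cite{v3}, it is prime \cite{ge}, and it is not strongly $1$-bounded \cite{s1b}. Jung's theorem on graphs of functions \cite{graphs} adds that if $\chi(X\cup\{z\})>-\infty$, then free entropy dimension satisfies $\delta_0(x,z)=\delta_0(x)+\delta_0(z)$ for every selfadjoint $x\in W^*(X)$, just as if $z$ were free from $X$.

Under smoothness hypotheses the resemblance comes from actual freeness. Small analytic perturbations of the semicircular law generate free group factors \cite{gs}. These factors have recently been shown to be all isomorphic \cite{iso}, and Shlyakhtenko \cite{sh1} has extracted from the proof a criterion by which suitable derivations give $M\cong M*L(\mathbb Z)$. His computation of $\delta_0$ for finitely presented hyperlinear groups \cite{sh2} rests on deforming $M$ inside $M*L(\mathbb F_\infty)$. Since the number $n$ is not remembered by the algebra, the basic structural question about finite free entropy is a qualitative one. Must $W^*(X)$ split as a free product, or at least admit a nontrivial deformation? In ergodic theory the corresponding answer is yes: by Austin's weak Pinsker theorem \cite{pinsker}, an ergodic transformation of positive entropy splits off a Bernoulli shift.

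We answer both questions negatively, and the counterexamples occur near \emph{every} tuple of finite free entropy. Given such an $X$, we change $x_2$ by an operator of small rank and obtain a tuple $Y$ with $\chi(Y)>\chi(X)-\epsilon$. The factor $M=W^*(Y)$ comes with an embedding into a matrix ultraproduct whose connected component, in the space of all embeddings, is just its unitary orbit. It follows that $M$ is not a free product, nor a nondegenerate amalgamated free product over a hyperfinite algebra, and that its continuous deformations in $M$ and in $M*L(\mathbb F_\infty)$ are inner. We can also put any separable Connes embeddable algebra inside $M$, and this gives continuum many such factors. We know of no earlier freely indecomposable factor with generators of finite free entropy.

The closest precedents are in sofic entropy. Austin \cite{model} introduced connectedness of model spaces as an invariant, and Bowen \cite{bowen} used disconnected model spaces to disprove the weak Pinsker property for free group actions. We also borrow the method of planting a solution and comparing with the unplanted model \cite{ac}, which produces shattering in spin glasses \cite{ems}. Those arguments have an external source of randomness, such as a random graph. Here there is none, and the matrices must supply their own disorder. To arrange this we use the recent theorem that every separable $\mathrm{II}_1$ factor is singly generated \cite{gen}. That preprint is the only recent result on which the proof depends.

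Section 1 fixes notation and states the results we quote. Section 2 constructs $Y$; the main result is Theorem \ref{main}. Section 3 contains the applications.

\section{preliminaries and notation}

Embeddings are unital and trace preserving. A matrix ultraproduct $\cM$ is a tracial ultraproduct of matrix algebras of sizes tending to infinity. An algebra is separable if its predual is, and embeddable if it embeds in some $\cM$. The set $\Emb(M,N)$ of embeddings of $M$ into $N$ carries the topology of pointwise $|\cdot|_2$-convergence. For separable $M$, the unitary orbits in $\Emb(M,\cM)$ are closed, by a diagonal argument.

The symbol $\tr$ is the normalized trace, $U_k$ is the unitary group, and $|\cdot|_2$ is the $2$-norm for the normalized trace of the algebra or corner at hand. For a tuple, $|z|_2^2=\sum|z_i|_2^2$. When $m$ divides $k$ we write $M_k=M_m\otimes M_{k/m}$ and speak of blocks and matrix units of \emph{level} $m$. The algebras $M_m$, with $m$ a power of $2$, generate the hyperfinite factor $\cR$. GUE and Ginibre matrices are normalized by $\mathbb E|g|_2^2=1$. We use Voiculescu's asymptotic freeness of independent Gaussian or Haar unitary matrices from bounded deterministic ones \cite{vfree}.

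\medskip

Let $\sigma_k$ be the law of $n$ independent GUE matrices after the first has been replaced by the diagonal matrix of its eigenvalues, in increasing order. This replacement does not change the distribution of the joint moments. The formula for the Gaussian density gives
\begin{equation}\label{gauss}
\chi(X)=\tfrac n2\log2\pi+\tfrac12|X|_2^2-I(X),
\end{equation}
where $I(X)=-\inf_{p,\gamma}\limsup_k k^{-2}\log\sigma_k(\Gamma_R(X;p,k,\gamma))$.

We will twice use the following \emph{selection principle}. Suppose that, along a sequence of sizes, $S_k$ are sets of tuples uniformly bounded in norm with $\sigma_k(S_k)\geq e^{-(v+o(1))k^2}$. After passing to a subsequence and to subsets obeying the same bound, all moments converge uniformly on $S_k$. We may include joint moments with countably many bounded deterministic sequences. To see this, divide the range of the first finitely many moments into small cells, keep a cell of largest measure, and diagonalize. The limiting tuple has $I\leq v$.

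\medskip

Relative entropy is denoted by $\KL$ and mutual information by $\mathcal I$. We use their chain rules, convexity and data processing, and the standard inequalities
\begin{equation}\label{kl}
\begin{gathered}
\KL(\mu|\lambda)\leq\log\int f^2\,d\lambda,\qquad
\mu\{f>e^B\}\leq\frac{\KL(\mu|\lambda)+1}{B},\\
\log\lambda(S)\geq-\frac{\KL(\mu|\lambda)+\log2}{\mu(S)},
\end{gathered}
\end{equation}
where $f=d\mu/d\lambda$ and $B>0$. Talagrand's inequality \cite{tal} says that a probability measure $\mu$ on Euclidean space can be coupled to the standard Gaussian measure $\lambda$ with mean square distance at most $2\KL(\mu|\lambda)$. For a standard Gaussian vector $g$ and a symmetric operator $A$ with $\|A\|\leq1/4$, diagonalization gives
\begin{equation}\label{mgf}
\mathbb E\exp\langle Ag,g\rangle\leq\exp(\Tr A+2\Tr A^2).
\end{equation}

\medskip

Call a pair $c=(c_1,c_2)$ of unitaries \emph{expanding} if, for all $x$ in the ambient algebra,
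\begin{equation}\label{exp}
|x-\tr(x)|_2\leq2\left(|[c_1,x]|_2^2+|[c_2,x]|_2^2\right)^{1/2}.
\end{equation}
Hastings \cite{has} proved that for two independent Haar unitaries the second eigenvalue of $\frac14\sum_i(\Ad c_i+\Ad c_i^*)$ tends to $\sqrt3/2$ in probability. Such a pair is therefore expanding with probability tending to $1$.

If $c$ is expanding in $M_m$, then \eqref{exp} also holds in $M_m\otimes N$, with $\tr$ replaced by the conditional expectation onto $N$. By polar decomposition, a unitary within $\delta$ of a von Neumann subalgebra in $2$-norm is within $2\delta$ of a unitary of that subalgebra. We also need the Araki--Yamagami inequality $\big|\,|x|-|y|\,\big|_2\leq\sqrt2\,|x-y|_2$ from \cite{ay}.

\medskip

Give $U_\ell^6$ the bi-invariant Riemannian metric induced by $|\cdot|_2$. Its geodesic distance lies between $|z-z'|_2$ and $\frac\pi2|z-z'|_2$. Its Ricci curvature is nonnegative, so by the Bishop--Gromov theorem the volume $\mathsf v(r)$ of a geodesic ball of radius $r$ satisfies
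\begin{equation}\label{bg}
\mathsf v(r')\leq(r'/r)^{6\ell^2}\mathsf v(r)\qquad(0<r\leq r').
\end{equation}

\medskip

Finally, the \emph{generator theorem} \cite[Theorem 1.2]{gen} states that every $\mathrm{II}_1$ factor with separable predual is generated by two selfadjoint elements. Such a factor is then also generated by two unitaries.

\section{disconnecting the microstates}

To find a fat Cantor set inside a compact subset of $\mathbb R^n$, one deletes thin open neighborhoods of a sequence of grids. The meshes tend to zero and the deleted volumes have a small sum. Each surviving point is then enclosed by walls at arbitrarily small scales.

For microstates the walls have to be described by traces, so coordinate grids are not available. We use instead a rapidly oscillating trace function $H(z;D)$ of six unitaries $z$ and $2K$ further matrices $D$. For a suitable random $D$, this function has a narrow peak at $z$, and prescribing its value confines $z$ to the peak. The peak can be made as narrow as we like without increasing $K$.

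The difficulty is that $D$ must belong to the algebra, and could move along with $z$. We therefore use two pieces $a,b$ of the tuple, and let each contain the matrices $D$ for the other. By the generator theorem, six unitaries in a small corner control the whole of a piece, including its $2K$ special matrices. The two pieces then hold each other in place. The cost in entropy is proportional to the area of the corner, so the construction can be carried out at infinitely many scales.

\medskip

We begin with a single scale. Throughout, $\eta=10^{-10}$. Fix $0<\beta\leq1/2$, an integer $K$ with
\begin{equation}\label{K}
\beta^2\eta^2K/8\geq6\log(5/\eta)+3,
\end{equation}
and an integer $L\geq1$. Let $\ell$ be a multiple of $32^L$.

Consider an alphabet of $32$ letters, made up of $z_1^{\pm1},\ldots,z_6^{\pm1}$ and twenty copies of $1$. A word $w$ of length $L$ can be evaluated at any $z\in U_\ell^6$. Index the minimal diagonal projections $q_w$ of $M_{32^L}\subset M_\ell$ by these words, and put
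\[
\kappa(z,z')=32^{-L}\sum_w\tr\big(w(z)^*w(z')\big).
\]

\begin{lemma}\label{kernel}
We have $0\leq\kappa\leq1$, $\kappa(z,z)=1$, and
\[
|\kappa(z,z')-\kappa(z,z'')|\leq\tfrac14\sqrt L\,|z'-z''|_2.
\]
If $(z_1,z_2)$ is expanding and $\kappa(z,z')\geq e^{-s}$, then there is $u\in U_\ell$ with $|z-uz'u^*|_2\leq120\sqrt{s/L}$.
\end{lemma}

\begin{proof}
Let $Tx$ be the average of $v(z)^*x\,v(z')$ over the $32$ letters $v$. The operator $T$ on $M_\ell$ is selfadjoint, its spectrum lies in $[1/4,1]$, and
\[
\kappa(z,z')=\langle T^L1,1\rangle,\qquad
\langle(1-T)x,x\rangle=\tfrac1{32}\sum_i|z_ix-xz_i'|_2^2.
\]
Thus $0\leq\kappa\leq1$. Since $1-T^L\leq L(1-T)$, we also have $1-\kappa(z,z')\leq\frac L{32}|z-z'|_2^2$. Cauchy--Schwarz bounds $|\kappa(z,z')-\kappa(z,z'')|$ by $(2-2\kappa(z',z''))^{1/2}$, and the first assertion follows.

If $\kappa(z,z')\geq e^{-s}$, the top eigenvalue of $T$ is at least $1-s/L$. Hence there is $x$ with $|x|_2=1$ and
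\[
\delta^2:=\sum_i|z_ix-xz_i'|_2^2\leq32s/L.
\]
Write $x=hu$ with $h\geq0$ and $u$ unitary. The Araki--Yamagami inequality, applied to the adjoints of $z_ix$ and $xz_i'$, gives $\sum_i|[z_i,h]|_2^2\leq2\delta^2$. By \eqref{exp},
\[
|x-u|_2^2=2(1-\tr h)\leq2\big(1-(\tr h)^2\big)=2|h-\tr h|_2^2\leq16\delta^2.
\]
Consequently $|z-uz'u^*|_2\leq(1+8\sqrt6)\delta\leq120\sqrt{s/L}$.
\end{proof}

Give $E=M_\ell^K$ the real inner product $\langle G,V\rangle=K^{-1}\sum_i\operatorname{Re}\tr(V_i^*G_i)$. We write $|\cdot|$ for the resulting norms on $E$ and $E\oplus E$. The real dimension of $E$ is $d=2K\ell^2$. If $G$ consists of independent Ginibre matrices, then $\sqrt d\,G$ is a standard Gaussian vector in $E$. For $D=(G,V)\in E\oplus E$ define
\[
O_zG=\Big(\sum_ww(z)G_iq_w\Big)_{i\leq K},\qquad H(z;D)=\langle O_zG,V\rangle.
\]
So different words act on different columns of $G$. The operator $O_z$ is orthogonal, and $\Tr(O_z^*O_{z'})=d\,\kappa(z,z')$.

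We smooth $H$ slightly. Let $h$ be uniformly distributed in the geodesic ball of radius $\eta/\sqrt L$ about the identity of $U_\ell^6$, and set
\[
\widetilde H(z;D)=\mathbb E_h\,H(hz;D).
\]
For fixed $K,L$ and norm-bounded $D$, \emph{the limit of $\widetilde H(z;D)$ as $\ell\to\infty$ along a given ultrafilter depends only on the limiting $*$-moments of $(z,D,(q_w))$.} Indeed, the law of $h$ is unchanged when its entries are conjugated by independent Haar unitaries. Condition on the conjugacy classes of these entries. By asymptotic freeness, the conditional mean of $H(hz;D)$ is then uniformly within $o(1)$ of a fixed polynomial in the $*$-moments of each $h_i$ and of $(z,D,(q_w))$.

Let $G,G'$ be independent Ginibre $K$-tuples. Write $\nu_0$ for the law of $(G,G')$ and $\nu_z$ for the planted law, that of $(G,\beta O_zG+G')$. The Gaussian shift formula gives $\KL(\nu_z|\nu_0)=\beta^2d/2$. The next lemma says that planting creates a peak at $z$.

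\begin{lemma}\label{peak}
Let $D$ have law $\nu_z$. With probability tending to $1$ as $\ell\to\infty$, uniformly in $z$, we have
\[
|\widetilde H(z';D')-\beta\kappa(z,z')|\leq17\beta\eta
\]
for all $z'\in U_\ell^6$ and $D'\in E\oplus E$ with $|z'-z|_2\leq2/\sqrt L$ and $|D'-D|\leq3\beta\eta$.
\end{lemma}

\begin{proof}
For fixed $z''$, the quantity $dH(z'';D)$ is a quadratic form in the standard Gaussian vector $\sqrt d\,(G,G')\in\mathbb R^{2d}$. Its matrix has norm at most $\beta+\frac12\leq1$ and trace $\beta d\kappa(z,z'')$. Applying \eqref{mgf} to $\pm\beta\eta/8$ times this matrix gives
\[
\mathbb P\big\{|H(z'';D)-\beta\kappa(z,z'')|>\beta\eta\big\}\leq2e^{-\beta^2\eta^2d/16}.
\]
Call $z''$ bad when this event occurs. By \eqref{bg} and \eqref{K}, the bad points within geodesic distance $5/\sqrt L$ of $z$ have expected volume at most $e^{-2\ell^2}\mathsf v(\eta/\sqrt L)$. With probability tending to $1$, their volume is at most $e^{-\ell^2}\mathsf v(\eta/\sqrt L)$ and both components of $D$ have norm $|\cdot|$ at most $2$. Assume this happens. In particular $|H(\,\cdot\,;D)|\leq4$.

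If $|z'-z|_2\leq2/\sqrt L$, then $hz'$ is always within geodesic distance $5/\sqrt L$ of $z$. It is therefore bad with probability at most $e^{-\ell^2}$. By Lemma \ref{kernel},
\[
|\widetilde H(z';D)-\beta\kappa(z,z')|\leq\beta\eta+\beta\eta/4+5e^{-\ell^2}\leq2\beta\eta
\]
for large $\ell$. Since each $O_{z''}$ is orthogonal, replacing $D$ by $D'$ changes $\widetilde H$ by at most $5|D-D'|\leq15\beta\eta$.
\end{proof}

The peak has height $\beta$. In contrast, the following lemma shows that if $z$ is random and well spread out, then $D$ is within $O(\beta^2)$ of a pure Gaussian.

\begin{lemma}\label{hide}
Let $(\Omega,\lambda)$ be a probability space, $z:\Omega\to U_\ell^6$ a measurable map, $\Omega_0\subset\Omega$ a measurable set, and $B>0$. Suppose that
\[
\lambda\{a'\in\Omega_0:\kappa(z(a),z(a'))\geq\beta^2\}\leq e^{-B-\beta^2d}\qquad(a\in\Omega_0).
\]
Then for every probability measure $\mu$ on $\Omega$, the mixture $\nu_\mu=\int\nu_{z(a)}\,d\mu(a)$ satisfies
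\[
\KL(\nu_\mu|\nu_0)\leq3\beta^4d+1+\frac{\beta^2d}2\left(\mu(\Omega\setminus\Omega_0)+\frac{\KL(\mu|\lambda)+1}B\right).
\]
\end{lemma}

\begin{proof}
The density of $\nu_z$ with respect to $\nu_0$ is
\[
f_z(G,V)=\exp\big(\beta d\langle O_zG,V\rangle-\beta^2d|G|^2/2\big).
\]
Integrating first in $V$ and then using \eqref{mgf},
\[
\int f_zf_{z'}\,d\nu_0=\mathbb E\exp\big(\beta^2d\langle O_zG,O_{z'}G\rangle\big)\leq\exp\big(\beta^2d\kappa(z,z')+2\beta^4d\big).
\]
We may assume $\KL(\mu|\lambda)<\infty$. Let $\Omega_1=\Omega_0\cap\{d\mu/d\lambda\leq e^B\}$ and $p=\mu(\Omega_1)$. If $p>0$, let $\mu_1$ be $\mu$ conditioned on $\Omega_1$. Under $\mu_1\times\mu_1$ the event $\kappa\geq\beta^2$ has probability at most $e^{-\beta^2d}/p$. The first inequality in \eqref{kl} gives
\[
\KL(\nu_{\mu_1}|\nu_0)\leq2\beta^4d+\log\big(e^{\beta^4d}+1/p\big)\leq3\beta^4d+\log(2/p).
\]
By convexity and $p\log(2/p)\leq1$,
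\[
\KL(\nu_\mu|\nu_0)\leq3\beta^4d+1+(1-p)\beta^2d/2,
\]
and this also holds when $p=0$. The second inequality in \eqref{kl} bounds $1-p$ as required.
\end{proof}

\begin{theorem}\label{main}
Let $n\geq2$ and let $X$ be a selfadjoint $n$-tuple with $\chi(X)>-\infty$. Let $Q$ be a separable embeddable tracial von Neumann algebra, and let $\epsilon>0$. There are a matrix ultraproduct $\cM$, a copy of $X$ in $\cM$, and a selfadjoint $n$-tuple $Y$ in $\cM$ such that, with $M=W^*(Y)$, the following hold.
\begin{enumerate}
\item[(a)] $y_i=x_i$ for $i\neq2$, and the support of $y_2-x_2$ has trace less than $\epsilon$.
\item[(b)] $\chi(Y)>\chi(X)-\epsilon$.
\item[(c)] $M$ is a $\mathrm{II}_1$ factor containing a copy of $Q$. There are a finite set $F\subset M$ and a constant $C$ such that
\[
|x-\varphi(x)|_2\leq C\max_{y\in F}|[x,y]|_2\qquad(x\in\cM).
\]
\item[(d)] The unitary orbit of the inclusion $M\subset\cM$ is an intersection of clopen subsets of $\Emb(M,\cM)$.
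\end{enumerate}
\end{theorem}

\begin{proof}
Assume $\epsilon<1/2$. It suffices to obtain (b) with an error $O(\epsilon)$ whose constant depends only on $X$. Fix a power of two $m_0>3/\epsilon$. The argument has five parts.

\medskip\noindent
Part 1: We first modify the microstates of $X$ so that they contain independent Gaussian blocks and generate an algebra containing $Q\,\overline\otimes\,\cR$.

Along a sequence of sizes $k$, choose norm-bounded sets $S_k$ whose moments converge uniformly to those of $X$, with $\sigma_k(S_k)\geq e^{-(I(X)+o(1))k^2}$. We may assume that each power of two eventually divides $k$. Indeed, deleting $o(k)$ rows and columns and rescaling turns GUE tuples into GUE tuples, and changes the moments of bounded tuples by $o(1)$.

Let $v_2,v_3,\ldots$ be unitaries generating $Q$, each repeated infinitely often. Write $M_k=M_{m(k)}\otimes M_{k/m(k)}$, with $m(k)$ a power of two and both sizes tending to infinity. Place unitary microstates for the $v_r$, denoted by the same letters, in the second factor. Together with the matrix units they converge to generators of $Q\,\overline\otimes\,\cR$. By the selection principle, we may assume that all joint moments with these deterministic matrices converge uniformly on $S_k$.

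Put $k_0=k/m_0$. A \emph{marked} matrix is obtained from a $k_0\times k_0$ Ginibre matrix as follows. For $2\leq r\leq r(k)$ put $s=4^r$, and consider the blocks $(p,q)$ of level $s$ with $q-p\equiv2$ or $3\pmod s$. Such a block has the form $s^{-1/2}g$ with $g$ Ginibre. Replace it by
\[
s^{-1/2}(v+s^{-2}g),\qquad v=\begin{cases}v_r&\text{if }(p,q)=(1,3),\\1&\text{otherwise.}\end{cases}
\]
Here $r(k)\to\infty$ sufficiently slowly. For an entry changed at step $r$, the column index minus the row index lies strictly between $k_0/s$ and $4k_0/s$ modulo $k_0$. Thus different steps change different entries, and the blocks $(2,1)$, $(3,1)$, $(3,2)$ of level $4$ are never changed. The relative entropy of a marked matrix with respect to a Ginibre matrix is at most
\[
\sum_{s=16,64,\ldots}2s\,(k_0/s)^2\,(s^{-4}+4\log s)\leq3k_0^2.
\]
With probability tending to $1$, step $r$ changes the matrix by $O(2^{-r})$ in norm.

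Sample a tuple from $\sigma_k$ conditioned on $S_k$. For $2\leq i\leq m_0$, replace the blocks $(1,i)$ and $(i,1)$ of level $m_0$ of its second entry by $m_0^{-1/2}A_i$ and $m_0^{-1/2}A_i^*$, where the $A_i$ are new independent marked matrices. Under $\sigma_k$ the replaced blocks are independent of everything else. So the resulting tuple has relative entropy at most
\begin{equation}\label{base}
(I(X)+\epsilon+o(1))k^2
\end{equation}
with respect to $\sigma_k$. With probability tending to $1$ its norm is bounded by a constant $R'$ depending only on $X$.

Write the blocks $(2,1)$ and $(3,1)$ of level $4$ of $A_2$ as $a/2$ and $b/2$. Let $W$ be the tuple with these two blocks and their adjoints set to zero. We identify the whole tuple with $(W,a,b)$. The matrices $a,b$ are independent Ginibre matrices of size $k/(4m_0)$, independent of $W$. Call their common law $\lambda$.

By asymptotic freeness and the norm estimate for step $r$, the family consisting of $W$, $a$ and the deterministic matrices converges in $*$-moments, in probability. Let $N$ be the von Neumann algebra of the limit. We keep the same letters for the limiting elements, and claim that
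\begin{equation}\label{reveal}
Q\,\overline\otimes\,\cR\subset W^*(W).
\end{equation}
Since $\chi(x_1)>-\infty$, the distribution of $x_1$ has no atoms. The first entry of $W$ is its strictly increasing quantile function, which generates the diagonal of $\cR$. We can therefore cut out the marked blocks inside $W^*(W)$.

Fix $s=4^r$. After rescaling, each block marked at step $r$ is within $2s^{-2}$ in norm of a matrix unit of level $m_0s$, or of $v_r$ times one. Regard the blocks as edges between their row and column indices. The blocks of each $A_i$ form a cycle of length $2s$, and these cycles share their row indices. Removing the edges that carry $v_r$ leaves a connected graph on all $m_0s$ indices, of diameter at most $4s$.

By multiplying along paths, we approximate every matrix unit of this level, and $v_r$ times it, within $O(1/s)$ in norm by an element of $W^*(W)$ supported on the same block. Summing blocks in distinct rows and columns does not increase the error. Hence $v_r$ and all matrix units of lower level are within $O(1/s)$ of $W^*(W)$. Letting $r\to\infty$ proves \eqref{reveal}.

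\medskip\noindent
Part 2: Next we choose the data for the walls, one set for each $j\geq1$.

Put $\beta_j=2^{-j}\epsilon\eta/4$ and $\alpha_j=\beta_j\eta/4$, and choose $K_j$ satisfying \eqref{K}. Choose increasing powers of two $m_j$ so large that
\begin{equation}\label{budget}
\sum_{j\geq1}\frac{2K_j}{m_j^2}\big(2\log(1/\alpha_j)+1\big)\leq(4m_0)^{-2}<\epsilon.
\end{equation}
Set $\ell_j=k/m_j$ and $d_j=2K_j\ell_j^2$. By \eqref{budget}, we can choose $2K_j$ blocks of size $\ell_j$ in $a$ for each $j$, with all these blocks disjoint. Rescale them to Ginibre matrices and call the resulting tuple $\Lambda_j(a)$. The $\Lambda_j(a)$ are independent, and each has the law $\nu_0$ for its own parameters.

The remaining choices are made separately for each $j$, and we drop this index. Let $c$ be the pair of unitary polar parts of two blocks of size $\ell$ inside the unchanged level $4$ block $(3,2)$ of $A_2$. These are independent Haar unitaries, and they are functions of $W$. They converge jointly with the other matrices to the polar parts of the limiting circular elements, since those have no kernel.

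Let $e$ be the first diagonal matrix unit of level $m$, so that $N=M_m\otimes eNe$. Inequality \eqref{exp} passes to the limit on polynomials and then holds on all of $eNe$. Thus $eNe$ is a separable $\mathrm{II}_1$ factor. By the generator theorem it is generated by a pair of unitaries $t=(t_1,t_2)$.

Approximate selfadjoint logarithms of the $t_i$ by polynomials in $W$, $a$ and the matrix units, and let the accuracy improve slowly with $k$. This gives measurable maps $t(W,a)\in U_\ell^2$ which converge to $t$, jointly with all the matrices above, in probability. We call the resulting countable family, with all $j$ included, the \emph{list} of $(W,a)$.

Choose $\tau>0$ with $(5\tau)^{1/(8m_0^2)}\leq e^{-3/\beta^2}$. Choose a matrix $P$ of $*$-polynomials such that $|a-P(t)|_2<\tau$ in the limit. Now take $L$ so large that the following hold.
\begin{enumerate}
\item[(L1)] There is an expanding pair $f$ in $M_{32^L}$.
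\item[(L2)] If pairs of unitaries $t',t''$ satisfy $|t'-t''|_2\leq120\sqrt{2\log(1/\beta)/L}$, then $|P(t')-P(t'')|_2\leq\tau$.
\item[(L3)] If two embeddings of $N$ agree on $M_m$ and differ on $t$ by at most $L^{-1/2}$, then they differ by less than $1/j$ on $W$ and $a$ in the norm $|\cdot|_2$, and by less than $\beta\eta$ on $\Lambda(a)$ in the norm $|\cdot|$.
\end{enumerate}
The last two conditions can be met because polynomials are $2$-norm Lipschitz on unitaries and $t$ generates $eNe$. It matters here that \eqref{K} and \eqref{budget} do not involve $L$. Regard $f$ as a pair in $M_\ell$, and define
\[
z(W,a)=\big(c(W),f,t(W,a)\big)\in U_\ell^6.
\]

For fixed $W$ we check the hypothesis of Lemma \ref{hide}, with $B=2k^2/\beta^2$. If $c(W)$ is expanding, put
\[
\Omega_0=\{a:|a-P(t(W,a))|_2<\tau\},
\]
and otherwise let $\Omega_0$ be empty. Then $a\in\Omega_0$ with probability tending to $1$.

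Suppose that $a,a'\in\Omega_0$, and that $z=z(W,a)$ and $z'=z(W,a')$ satisfy $\kappa(z,z')\geq\beta^2$. Lemma \ref{kernel} gives a unitary $u$ with
\[
|z-uz'u^*|_2\leq\delta:=120\sqrt{2\log(1/\beta)/L}.
\]
Both tuples begin with $c(W)$, so by \eqref{exp} $u$ is within $4\delta$ of a scalar unitary. Hence $|z-z'|_2\leq21\delta$. We take $L$ large enough that (L2) holds with $21\delta$ in place of $\delta$, and conclude that $|a-a'|_2\leq3\tau$.

A ball of radius $r\sqrt D$ in $\mathbb R^D$ has standard Gaussian measure at most $(r\sqrt e)^D$. The real dimension of $a$ is $k^2/(8m_0^2)$, so the set of such $a'$ has $\lambda$-measure at most
\[
(5\tau)^{k^2/(8m_0^2)}\leq e^{-3k^2/\beta^2}\leq e^{-B-\beta^2d}.
\]
The last step uses $d\leq k^2$, which follows from \eqref{budget}.

\medskip\noindent
Part 3: Fix $J$ and let $k$ be large. We couple $(W,a)$ to Gaussian tuples $\Xi_j,\Theta_j$, for $j\leq J$, so that $\Xi_j$ is close to $\Lambda_j(a)$ and $\Theta_j$ is close to a sample planted at $z_j(W,a)$.

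Let $\Xi_j=(1-\alpha_j^2)^{1/2}\Lambda_j(a)+\alpha_jZ_j$, where the $Z_j$ are new independent Ginibre tuples. Put $\omega_0=(W,\Xi_1,\ldots,\Xi_J)$. The $\Xi_j$ are independent Ginibre tuples, independent of $W$, and
\[
\mathcal I(a;\omega_0)=\sum_{j\leq J}2d_j\log(1/\alpha_j).
\]

Suppose that $\omega_{j-1}$ has been defined. Given all previous variables, sample $D_j$ from $\nu_{z_j(W,a)}$. Choose, measurably in $\omega_{j-1}$, an optimal coupling between $\nu_0$ and the conditional law of $D_j$ given $\omega_{j-1}$. Use this coupling to sample $\Theta_j$ from $(\omega_{j-1},D_j)$ with new randomness, and set $\omega_j=(\omega_{j-1},\Theta_j)$. Then $\Theta_j$ has law $\nu_0$ and is independent of $\omega_{j-1}$. Moreover,
\[
\mathcal I(a;\Theta_j\mid\omega_{j-1})\leq\mathcal I(a;D_j\mid\omega_{j-1})\leq\mathbb E\,\KL(\nu_{z_j(W,a)}|\nu_0)=\beta_j^2d_j/2.
\]
By the chain rule and \eqref{budget},
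\begin{equation}\label{info}
\mathcal I(a;\omega_j)\leq\epsilon k^2\qquad(0\leq j\leq J).
\end{equation}

Apply Lemma \ref{hide} to the conditional law $\mu$ of $a$ given $\omega_{j-1}$. This conditioning fixes $W$, and $\nu_\mu$ is the conditional law of $D_j$. By \eqref{info} the mean of $\KL(\mu|\lambda)$ is at most $k^2$. The mean of $\mu(\Omega\setminus\Omega_0)$ tends to zero. Hence $\mathbb E\,\KL(\nu_\mu|\nu_0)\leq4\beta_j^4d_j$ for large $k$. Talagrand's inequality gives $\mathbb E|D_j-\Theta_j|^2\leq8\beta_j^4$, and so
\[
\sum_{j\leq J}\mathbb P\{|D_j-\Theta_j|>\beta_j\eta\}\leq\sum_{j\geq1}8\beta_j^2/\eta^2=\epsilon^2/6.
\]
Also $|\Xi_j-\Lambda_j(a)|\leq2\alpha_j+o(1)$ in probability. Thus, with probability at least $1-\epsilon^2/6-o(1)$, for every $j\leq J$ the sample $D_j$ satisfies the conclusion of Lemma \ref{peak} and
\begin{equation}\label{close}
|\Xi_j-\Lambda_j(a)|\leq\beta_j\eta,\qquad|\Theta_j-D_j|\leq\beta_j\eta.
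\end{equation}

\medskip\noindent
Part 4: We now join two copies of this construction and extract $Y$.

The law of $(W,\Xi,\Theta)$ is invariant under exchanging $\Xi=(\Xi_j)$ with $\Theta=(\Theta_j)$. Discard the original $b$. Take the conditional law of $(a,(D_j))$ given $(W,\Xi,\Theta)$, evaluate it at the exchanged point $(W,\Theta,\Xi)$, and use it to sample $(b,(D_j'))$ with new randomness. Then $(W,\Theta,\Xi,b,(D'_j))$ has the same law as $(W,\Xi,\Theta,a,(D_j))$.

Given $W$, both $a$ and $b$ still have law $\lambda$. They are conditionally independent given $\omega_J$, so $\mathcal I(a;b\mid W)\leq\epsilon k^2$ by \eqref{info}. This mutual information is exactly the amount by which the relative entropy in \eqref{base} increases. The new tuple $(W,a,b)$ therefore has relative entropy at most $(I(X)+3\epsilon)k^2$ with respect to $\sigma_k$ when $k$ is large.

If \eqref{close} holds for both copies, then $|D_j-\Lambda_j(b)|\leq2\beta_j\eta$ and $|D_j'-\Lambda_j(a)|\leq2\beta_j\eta$. So, for a sufficiently large size $k=k_J$, the tuple $(W,a,b)$ has the following properties with probability at least $1-\epsilon$.
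\begin{enumerate}
\item[(G1)] Its norm is at most $R'$, and it agrees with a member of $S_k$ outside the blocks replaced in Part 1.
\item[(G2)] In a fixed enumeration, the first $J$ $*$-moments of the list of $(W,a)$, and of the list of $(W,b)$, are within $1/J$ of their limits. For $j\leq J$ the pair $c_j(W)$ is expanding.
\item[(G3)] For $j\leq J$, if $|z'-z_j(W,a)|_2\leq2/\sqrt{L_j}$ and $|D'-\Lambda_j(b)|\leq\beta_j\eta$, then
\[
|\widetilde H(z';D')-\beta_j\kappa(z_j(W,a),z')|\leq17\beta_j\eta.
\]
The same holds with $a$ and $b$ exchanged.
\end{enumerate}
By the last inequality in \eqref{kl}, the set of such tuples has $\sigma_k$-measure at least $e^{-(v+o(1))k^2}$, where $v=(I(X)+3\epsilon)/(1-\epsilon)$.

Apply the selection principle to these sets as $J\to\infty$, and choose one tuple from each remaining set. The chosen tuples define $Y$ in a matrix ultraproduct $\cM$, and $I(Y)\leq v$. The members of $S_k$ in (G1) define a copy of $X$. The support of $y_2-x_2$ has trace at most $2/m_0$, which proves (a). Since the norms are bounded in terms of $X$, we also have $|Y|_2^2-|X|_2^2=O(\epsilon)$. Now (b) follows from \eqref{gauss}.

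By (G2), the two lists define embeddings $\iota_a,\iota_b:N\to\cM$ which agree on $W^*(W)$. The blocks containing $a$ and $b$ are cut out of $y_2$ by spectral projections of $y_1$. Together with \eqref{reveal}, this shows that
\[
M=W^*(Y)=\iota_a(N)\vee\iota_b(N).
\]
In particular $M$ contains $Q\,\overline\otimes\,\cR$. It also contains the matrix units of level $m_1$ and a pair that is expanding in the corresponding corner of $\cM$. Taking these elements as $F$ gives the inequality in (c), and that inequality implies that $M$ is a factor.

\medskip\noindent
Part 5: It remains to prove (d). Fix $j$ and drop it from the notation. Let $z^a,z^b$ be the tuples of unitaries in $eMe$ represented by $z(W,a)$ and $z(W,b)$. Let $\mathcal A=M_m\otimes M_{32^L}\subset\cR$. For $\theta\in\Emb(M,\cM)$ define
\[
\rho(\theta)=\inf_{\theta'}\ \max\big(|\theta'(z^a)-z^a|_2,\ |\theta'(z^b)-z^b|_2\big),
\]
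where $\theta'$ runs over the unitary conjugates of $\theta$ that are the identity on $\mathcal A$. Any two embeddings of $\mathcal A$ are conjugate, and nearby ones are conjugate by a unitary near $1$. Hence $\rho$ is finite and continuous. We claim that
\begin{equation}\label{gap}
\rho(\theta)<L^{-1/2}\quad\Longrightarrow\quad\rho(\theta)\leq\tfrac12L^{-1/2}.
\end{equation}

We may assume that $\theta$ fixes $\mathcal A$ and moves each of $z^a,z^b$ by less than $L^{-1/2}$. Apply (L3) to $\iota_b$ and $\theta\iota_b$. It shows that $\theta$ moves $\Lambda(b)$ by less than $\beta\eta$. Lift $\theta(z^a)$ to tuples $z'$ of unitary matrices, and lift $\theta(\Lambda(b))$ to norm-bounded tuples $D'$. Then (G3) applies, along the ultrafilter, both to $(z',D')$ and to $(z(W,a),\Lambda(b))$.

Since $\theta$ preserves the trace and fixes the $q_w$, these two pairs give the same limiting value of $\widetilde H$. Comparing the two estimates in (G3), we obtain along the ultrafilter
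\[
\kappa(z(W,a),z')\geq1-35\eta\geq e^{-36\eta}.
\]
The same argument applies with $a$ and $b$ exchanged. By Lemma \ref{kernel} there are unitaries $u_a,u_b\in e\cM e$ such that
\[
|z^a-u_a\theta(z^a)u_a^*|_2\leq r,\qquad|z^b-u_b\theta(z^b)u_b^*|_2\leq r,\qquad r=720\sqrt{\eta/L}.
\]

Let $\theta_1=\Ad(1\otimes u_a)\circ\theta$ and $u=u_bu_a^*$. Both tuples begin with the same pair $c$, so $|c-ucu^*|_2\leq2r$. By \eqref{exp}, $u$ is within $8r$ of a scalar unitary. Hence $\theta_1$ moves each of $z^a,z^b$ by at most $r+16\sqrt6\,r\leq41r$.

The embedding $\theta_1$ fixes $M_m$. On $M_{32^L}\subset e\cM e$ it equals $\Ad u_0$ for some unitary $u_0$, and it moves the expanding pair $f$ by at most $r$. So $u_0$ is within $4r$ of a unitary $u_1$ commuting with $M_{32^L}$. The embedding $\Ad(1\otimes u_1u_0^*)\circ\theta_1$ fixes $\mathcal A$, and it moves each of $z^a,z^b$ by at most
\[
41r+8\sqrt6\,r\leq61r<\tfrac12L^{-1/2}.
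\]
This proves \eqref{gap}.

By \eqref{gap}, the set $\mathcal C_j=\{\theta:\rho_j(\theta)<L_j^{-1/2}\}$ is clopen. It contains the unitary orbit of the inclusion. By (L3), each member of $\mathcal C_j$ has a unitary conjugate that moves $Y$ by $O(1/j)$. Thus $\bigcap_j\mathcal C_j$ lies in the closure of that orbit. The orbit is closed, so (d) follows.
\end{proof}

The choice of tuples in Part 4 was arbitrary. So the enclosed microstates are not exceptional: they fill sets whose volume alone gives the lower bound in (b).

\section{deformations and free products}

In this section $M\subset\cM$ is as in Theorem \ref{main}.

\begin{corollary}\label{inner}
If $M\subset\widetilde M\subset\cM$ is an intermediate von Neumann algebra, then the connected component of the inclusion in $\Emb(M,\widetilde M)$ consists of the maps $\Ad u$ with $u$ a unitary of $\widetilde M$. This applies to $\widetilde M=M$, so the identity component of $\operatorname{Aut}(M)$ is $\operatorname{Inn}(M)$. It also applies to $\widetilde M=M*_BP$ whenever $P$ is separable and embeddable and $B$ is a common hyperfinite subalgebra, for example to $M*L(\mathbb F_\infty)$.
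\end{corollary}

\begin{proof}
By (d), every member of the component is $\Ad u$ for some unitary $u\in\cM$. By (c), $u$ is unique up to a scalar and, modulo scalars, depends continuously on the embedding in $2$-norm. So if $\Ad u$ and $\Ad u'$ are sufficiently close members of the component, then $\varphi(u'u^*)\neq0$.

In that case $E_{\widetilde M}(u'u^*)$ is a nonzero intertwiner between the two embeddings. Since $M'\cap\cM=\mathbb C$, it is a scalar multiple of $u'u^*$, and hence $u'u^*\in\widetilde M$. The condition $u\in\widetilde M$ is therefore locally constant on the component, so it holds throughout. Conversely, the unitary group of $\widetilde M$ is connected.

For the last assertion we use a theorem of Popa \cite[Corollary 0.2]{popa}. It says that if two separable subalgebras of $\cM$ contain copies of a hyperfinite algebra $B$, then one of them can be unitarily conjugated so that the two generate their amalgamated free product over $B$. Thus $M\subset M*_BP\subset\cM$.
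\end{proof}

Free products always have a deformation, obtained by rotating one of the two factors as in \cite{ipp}. This gives the next result. All free products are taken with respect to the trace.

\begin{corollary}\label{free}
$M$ is not a free product $M_1*M_2$ with $M_1,M_2\neq\mathbb C$. Nor is it an amalgamated free product $M_1*_BM_2$ in which $B$ is hyperfinite and each $M_i$ contains a unitary $u_i$ with $E_B(u_i)=0$.
\end{corollary}

\begin{proof}
Suppose that $M=M_1*_BM_2$, with $B=\mathbb C$ in the first case. By Popa's theorem, we may realize $\widetilde M=M*_B(B\,\overline\otimes\,L^\infty[-\pi,\pi])$ in $\cM$. Let $v_s$ be the function $x\mapsto e^{isx}$. There is an embedding $\theta_s:M\to\widetilde M$ that is the identity on $M_1$ and $\Ad v_s$ on $M_2$. These embeddings form a continuous path starting at the inclusion. By (d) and (c), they are implemented by unitaries tending to $1$ in $2$-norm as $s\to0$. Hence
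\begin{equation}\label{uniform}
\sup\{|\theta_s(x)-x|_2:x\in M,\ \|x\|\leq1\}\longrightarrow0.
\end{equation}

On the other hand, if $x$ is a reduced word with $p$ letters from $M_2$, then freeness gives $E_M\theta_s(x)=|\varphi(v_s)|^{2p}x$. Here $|\varphi(v_s)|<1$ for $s\neq0$. In the amalgamated case, the unitaries $x=(u_1u_2)^p$ contradict \eqref{uniform}.

In the first case, choose nontrivial projections $e_i\in M_i$. The formula above shows that $E_M\theta_s$ is a compact operator on $L^2(W^*(e_1,e_2))$ for $s\neq0$. The distribution of $e_1e_2e_1$ has a nonzero continuous part. So $W^*(e_1,e_2)$ contains partial isometries $x_p$ of constant nonzero $2$-norm tending weakly to zero. For every $s\neq0$ we get $\langle\theta_s(x_p),x_p\rangle\to0$, which again contradicts \eqref{uniform}.
\end{proof}

Finally, varying $Q$ produces many examples.

\begin{corollary}
Let $n\geq2$, $\chi(X)>-\infty$ and $\epsilon>0$. The tuples $Y$ satisfying (a) and (b) of Theorem \ref{main} generate continuum many pairwise nonisomorphic $\mathrm{II}_1$ factors with the properties in Corollaries \ref{inner} and \ref{free}. In particular this holds when $X$ is a free semicircular pair.
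\end{corollary}

\begin{proof}
Nicoara, Popa and Sasyk \cite{nps} give a family $(Q_\alpha)_{\alpha\in\mathbb T}$ of separable embeddable algebras, twisted group algebras of $\mathbb Z^2\rtimes SL_2(\mathbb Z)$, such that a separable $\mathrm{II}_1$ factor contains $Q_\alpha$ for at most countably many $\alpha$. Apply Theorem \ref{main} with $Q=Q_\alpha$ for each $\alpha$.
\end{proof}

\end{document}
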